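\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\GT}{\operatorname{\mathbf{GT}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\wrt}[1]{\,\mathrm{d}#1}

\begin{document}

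\title[A sharp reverse Minkowski theorem for flat tori]
{A sharp reverse Minkowski theorem for gaussian contractions and waists of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly how evenly a contraction can spread gaussian measure over a flat torus.
The optimal constant is given by the least volume of a subtorus.
In particular, the Haar measure on the torus of any stable lattice is a $1$-Lipschitz image of $e^{-\pi|x|^2}\wrt{x}$, as it is for $\Z^n$.
This removes the universal dilation from the gaussian comparison recently obtained by Letwin, Reis and Rothvoss.
As a consequence, we prove a waist inequality for all flat tori that is sharp at every vertex of the canonical polygon of the lattice, and show that $\Z^n$ minimises every waist among stable lattices.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

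The reverse Minkowski theorem, conjectured by Dadush and proved by Regev and Stephens-Davidowitz \cite{RSD24}, says that a lattice with no dense sublattice has few short vectors.
Behind it lies the expectation that $\Z^n$ is the extreme example of such a lattice, and the problem of finding tight forms of the theorem was raised in \cite{RSD24}.
A basic feature of $\Z^n$ is that the uniform measure on $\R^n/\Z^n$ is the image of a gaussian measure under a contraction.
This accounts for the dimension-free isoperimetric, spectral and waist inequalities on the standard torus.
The purpose of this paper is to show that every stable lattice has this feature \emph{with the same constant as $\Z^n$}, and to find the optimal constant for all other lattices.

A \emph{lattice} is a discrete subgroup $L$ of a euclidean space.
We write $\rk L$ for its rank and $\det L$ for its covolume in its linear span, with $\det\{0\}=1$.
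We call $L$ \emph{weakly stable} if $\det L'\geq 1$ for all sublattices $L'$ of $L$, and \emph{stable} if in addition $\det L=1$.
A lattice $L$ of full rank in $\R^n$ gives rise to the flat torus $\T_L=\R^n/L$, with Riemannian measure $\vol$ and Haar probability measure $m=\vol/\det L$.
The measure $e^{-\pi|x|^2}\wrt{x}$ on $\R^N$ is denoted by $\gamma_N$, and its image under a map $\Phi$ by $\Phi_*\gamma_N$.

\begin{defn}\label{def:GT}
The \emph{gaussian transport constant} $\GT(L)$ is the infimum of the numbers $C$ for which there exist a positive integer $N$ and a $1$-Lipschitz map $\Phi:\R^N\to\T_L$ such that
\[
\Phi_*\gamma_N\leq C\vol .
\]
\end{defn}

Comparing total masses, we see that $C\geq 1/\det L$, and that the inequality with $C=1/\det L$ means that $\Phi_*\gamma_N=m$.
For $\Z^n$ this value is achieved by applying the map $x\mapsto\int_0^x e^{-\pi u^2}\wrt{u}$ in each coordinate.
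A general stable lattice has no basis that is close to orthonormal, and this construction is not available.

The closest earlier result is due to Letwin, Reis and Rothvoss \cite{LRR}.
When the dual lattice $L^*$ is weakly stable, they lift $m$ to a strongly log-concave density on $\R^n$.
They show that such lifts characterise these lattices up to a universal dilation, and they deduce the reverse Minkowski theorem by gaussian comparison.
By Caffarelli's contraction theorem \cite{Caf}, their lift gives a map from $\gamma_n$ to $m$ whose Lipschitz constant is bounded by a universal constant.
As we explain in Section \ref{sec:rem}, the bound obtained in this way cannot be optimal for any stable lattice.
Related spectral and isoperimetric estimates for $\T_L$, in terms of the covariance of a fundamental domain, are given by E.~Milman \cite{Mil26}.
For an extremal property of $\Z^n$ of a different kind, concerning the Epstein zeta function, see \cite{ERSD}.

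Our main theorem states that subtori are the only obstruction to gaussian transport.
Define
\[
\beta(L)=\min\{\det L' : L' \text{ is a sublattice of } L\},
\]
where both $\{0\}$ and $L$ are allowed.

\begin{thm}\label{thm:main}
Let $L$ be a lattice of full rank in $\R^n$.
Then
\[
\GT(L)=\frac{1}{\beta(L)} ,
\]
and the infimum is attained by a map defined on $\R^n$.
\end{thm}

The measure-preserving case is governed by the quantity
\[
\delta(L)=\max\{(\det W)^{-1/\rk W} : W \text{ is a nonzero sublattice of } L^*\}.
\]
This is the largest value of $\vol(T')^{1/\dim T'}$ over the nontrivial quotient tori $T'$ of $\T_L$.
It is equal to $1$ when $L$ is stable.

\begin{cor}\label{cor:Haar}
There is an $s$-Lipschitz map $\Phi:\R^n\to\T_L$ such that $\Phi_*\gamma_n=m$ if and only if $s\geq\delta(L)$.
In particular, a lattice of determinant $1$ is stable if and only if $m$ is a $1$-Lipschitz image of $\gamma_n$.
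\end{cor}

Knowing the exact constant leads to a sharp geometric inequality.
For a closed subset $X$ of $\T_L$, let $X_r$ be its closed $r$-neighbourhood, and let
\[
\calM^{j}(X)=\liminf_{r\to0}\frac{\vol(X_r)}{v_{n-j}\,r^{n-j}}
\]
be its lower $j$-dimensional Minkowski content; here $v_k$ is the volume of the unit ball in $\R^k$.
The \emph{canonical polygon} of $L$ is the greatest convex function $P_L$ on $[0,n]$ such that $P_L(\rk L')\leq\log\det L'$ for all sublattices $L'$ of $L$.

\begin{cor}\label{cor:waist}
Suppose that $0\leq j<n$ and that $Y$ is a manifold whose universal cover is homeomorphic to $\R^{n-j}$.
Then for every continuous map $f:\T_L\to Y$ there exists $y\in Y$ such that
\[
\calM^{j}(f^{-1}(y))\geq\exp P_L(j).
\]
If $P_L(j)=\log\det L'$ for a sublattice $L'$ of rank $j$, and in particular if $P_L$ has a vertex at $j$, then there is a homomorphism of $\T_L$ onto a torus all of whose fibres attain this bound.
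\end{cor}

Call the infimum of $\sup_y\calM^j(f^{-1}(y))$, over all such $Y$ and $f$, the \emph{$j$-waist} of $\T_L$.
If $L$ is stable, then $P_L=0$, so every waist of $\T_L$ is at least $1$.
Every waist of $\R^n/\Z^n$ is equal to $1$.
Thus $\Z^n$ is extremal among stable lattices, in all dimensions and for all $j$.
Waist inequalities for boxes and rectangular tori were proved by Klartag \cite{Kl} and by Akopyan, Hubard and Karasev \cite{AHK}.
Our passage from a contraction to a waist inequality follows Klartag's treatment of the cube.

The usual gaussian comparison principles also apply, now with explicit constants.
Let $\alpha(L)$ be the largest $\alpha$ such that $\alpha\Ent_m(f^2)\leq2\int|\nabla f|^2\wrt{m}$ for all smooth real functions $f$ on $\T_L$.

\begin{cor}\label{cor:functional}
Let $L$ be a lattice of full rank in $\R^n$.
\begin{enumerate}
\item If $X\subseteq\T_L$ is closed and $m(X)=\gamma_1((-\infty,u])$, then $m(X_r)\geq\gamma_1((-\infty,u+r/\delta(L)])$ for all $r>0$.
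\item The logarithmic Sobolev constant satisfies $2\pi\leq\alpha(L)\,\delta(L)^2\leq2\pi e^2$.
\end{enumerate}
\end{cor}

\begin{example}[Counting lattice points]
Let $\Lambda$ be weakly stable of rank $n$, and apply Corollary \ref{cor:Haar} with $L=\Lambda^*$ and $s=1$.
Composition with $\Phi$ embeds $L^2(m)$ isometrically in $L^2(\gamma_n)$ and does not increase Dirichlet integrals.
The two Dirichlet forms have eigenvalues $4\pi^2|k|^2$, where $k\in\Lambda$, and $2\pi(l_1+\dots+l_n)$, where the $l_i$ are nonnegative integers.
By the min--max principle, the $i$th term of the first list is at least the $i$th term of the second when both are arranged in increasing order.
Hence
\[
\sum_{k\in\Lambda}e^{-\pi t|k|^2}\leq(1-e^{-t/2})^{-n}
\qquad\forall t>0 .
\]
The right hand side is at most $3/2$ when $t=2\log(3n)$, so we recover the reverse Minkowski theorem.
This comparison of eigenvalues is due to E.~Milman \cite{Mil18}, and its use for lattices is from \cite{LRR}.
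\end{example}

The proof of Theorem \ref{thm:main} has two ingredients.
The first is the transport map generated by a heat flow, as used by Kim and Milman \cite{KM}; see also \cite{BBD, Sh} for flows with a variable covariance matrix.
We control its derivative by a correlation inequality of Regev and Stephens-Davidowitz \cite{RSD17}.
The second ingredient, which is the new one, is the choice of the flow.
We let the covariance follow a path that maximises a certain action.
The Euler--Lagrange equation of this action, together with its natural boundary conditions, is exactly what makes the transport map a contraction.
The growth rate of the maximal action bounds the density of the image measure.
Since only a growth rate is needed, we may estimate the action by crude reduction theory, and the dimension-dependent errors disappear in the limit.

The paper is arranged as follows.
Section \ref{sec:background} collects the results that we quote.
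In Section \ref{sec:sim} we prove the lower bound for $\GT(L)$ and reduce the upper bound to a boundary value problem, which is solved in Section \ref{sec:var}.
In Section \ref{sec:gen} we estimate the action and prove Theorem \ref{thm:main} and its corollaries.
Section \ref{sec:rem} contains two further remarks.

\begin{rem}
The constants in Theorem \ref{thm:main} and Corollaries \ref{cor:Haar} and \ref{cor:waist} are optimal in the senses stated.
We make no such claim for Corollary \ref{cor:functional} or the example.
In particular, we do not settle the question from \cite{RSD24} of whether $\Z^n$ has the largest theta function among stable lattices at every scale; see \cite{Kom} for a recent account of that problem.
\end{rem}

\section{Notation and background}\label{sec:background}

From now on, $L$ is a fixed lattice of full rank in $\R^n$, and $\Lambda=L^*$.
We write $\calP$ for the cone of positive definite symmetric $n\times n$ matrices, ordered as quadratic forms.
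Given a subspace $E$ of $\R^n$, we write $S|_E$ for the matrix of the restriction of the form $S$ to $E$ in an orthonormal basis.
Empty determinants are equal to $1$.
We shall use Fischer's inequality
\begin{equation}\label{eq:Fischer}
\det S\leq\det(S|_E)\det(S|_{E^\perp})
\qquad\forall S\in\calP.
\end{equation}

\subsection{Sublattices and duality}
A sublattice is \emph{primitive} if it is the intersection of the lattice with a subspace.
Replacing a sublattice by the primitive sublattice with the same span does not increase its determinant.
The map $L'\mapsto W=\Lambda\cap(L')^\perp$ is a bijection from the primitive sublattices of $L$ to those of $\Lambda$, and $\det W=\det L'/\det L$.
The torus $\R^n/(L+\operatorname{span}L')$ has dimension $\rk W$ and volume $1/\det W$.
Consequently,
\begin{equation}\label{eq:nu}
\nu:=\frac{\det L}{\beta(L)}=\max_{W}\frac1{\det W},
\end{equation}
where $W$ runs over all sublattices of $\Lambda$.

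\subsection{The canonical filtration}\label{ssec:HN}
A nonzero lattice is \emph{semistable} if it is a dilate of a stable lattice.
Every nonzero vector in a semistable lattice $Q$ has length at least $(\det Q)^{1/\rk Q}$, and the dual of a semistable lattice is semistable.
Quotients by primitive sublattices are regarded as lattices by orthogonal projection.

The following facts are due to Stuhler \cite{St} and Grayson \cite{Gra}; see also \cite[Section 2]{RSD24}.
Each vertex of the canonical polygon of a lattice, including the two endpoints, is realised by a unique sublattice.
These sublattices are primitive and form a chain, and the successive quotients are semistable.

We apply this to the lattices $S^{1/2}\Lambda$, where $S\in\calP$.
For a sublattice $W$ of $\Lambda$ with span $E$, set
\begin{equation}\label{eq:d}
d_S(W)=2\log\det(S^{1/2}W)=\log\det(S|_E)+2\log\det W .
\end{equation}
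We obtain a chain $\{0\}=W_0\subset W_1\subset\dots\subset W_l=\Lambda$, depending on $S$, whose quotients $Q_i=S^{1/2}W_i/S^{1/2}W_{i-1}$ are semistable.
Write $n_i=\rk Q_i$ and $\det Q_i=e^{n_i\mu_i/2}$; then $\mu_1<\dots<\mu_l$.
For real $r$, let $W(S,r)$ be the last $W_i$ for which $\mu_i\leq r$, or $\{0\}$ if there is none.
By convexity of the polygon,
\begin{equation}\label{eq:G}
G_r(S):=\max_W\bigl(r\rk W-d_S(W)\bigr)=\sum_i n_i\max(r-\mu_i,0),
\end{equation}
and the maximum is attained at $W(S,r)$.

\subsection{Gaussian mass}
For a lattice $Q$, set $\rho(Q)=\sum_{x\in Q}e^{-\pi|x|^2}$.
Poisson summation shows that $\rho(Q)=\rho(Q^*)/\det Q$, and that no translate of $Q$ has greater mass than $Q$.
Summing over cosets, we see that
\begin{equation}\label{eq:submult}
\rho(Q)\leq\rho(Q')\,\rho(Q/Q')
\end{equation}
for all primitive sublattices $Q'$ of $Q$.

Let $\omega(\mu)$ be the supremum of $\log\rho(Q)$ over the lattices $Q$ of rank at most $n$ whose nonzero vectors satisfy $|x|^2\geq e^\mu$.
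Such a lattice has at most $(1+2Re^{-\mu/2})^n$ points of length at most $R$.
Hence $\omega$ is finite, nonnegative and nonincreasing, and $\omega(\mu)\to0$ as $\mu\to\infty$.

\subsection{The heat kernel}
For $S\in\calP$, define
\begin{equation}\label{eq:Poisson}
p_S(y)=\sum_{k\in\Lambda}e^{-\pi\ip{Sk}{k}}e^{2\pi i\ip{k}{y}}
=\frac{\det L}{\sqrt{\det S}}\sum_{x\in L}e^{-\pi\ip{S^{-1}(x+y)}{x+y}} .
\end{equation}
Then $0<p_S\leq p_S(0)$, and $p_S\,m$ is the image of $\gamma_n$ under the map $z\mapsto S^{1/2}z+L$.
Set
\[
F(S)=\log p_S(0)=\log\rho(S^{1/2}\Lambda)
\qquad\text{and}\qquad
\Sigma(S)=\frac{2\pi}{p_S(0)}\sum_{k\in\Lambda}kk^{\mathsf T}e^{-\pi\ip{Sk}{k}} .
\]
The function $F$ is smooth, nonnegative and decreasing on $\calP$.
The derivative of $2F$ at $S$ in the direction $B$ is $-\tr(\Sigma(S)B)$.

The main theorem of \cite{RSD17}, applied to the lattice $S^{-1/2}L$, states that the function $g=p_S/p_S(0)$ satisfies
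\[
g(y+v)\,g(y-v)\geq g(y)^2g(v)^2
\qquad\forall y,v\in\R^n .
\]
Taking logarithms and expanding to second order in $v$, we obtain
\begin{equation}\label{eq:Hessian}
\nabla^2\log p_S(y)\geq\nabla^2\log p_S(0)=-2\pi\,\Sigma(S)
\qquad\forall y\in\R^n .
\end{equation}

\subsection{The gaussian waist theorem}
We use the following theorem of Gromov \cite{Gro}; see \cite{Kl} for a detailed proof.
If $1\leq k\leq N$ and $\psi:\R^N\to\R^k$ is continuous, then there exists $z\in\R^k$ such that
\begin{equation}\label{eq:Gromov}
\gamma_N(\psi^{-1}(z)+rB^N)\geq\gamma_k(rB^k)
\qquad\forall r>0,
\end{equation}
where $B^k$ is the closed unit ball in $\R^k$.
This result is not needed for the construction of our maps.

\section{Reductions}\label{sec:sim}

In this section we show that subtori obstruct gaussian transport, and then describe a family of contractions.

\subsection{Passing to quotient tori}

\begin{lem}\label{lem:waist}
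Suppose that $\Phi:\R^N\to\T_L$ is $s$-Lipschitz and $\Phi_*\gamma_N\leq C\vol$.
Let $j$, $Y$ and $f$ be as in Corollary \ref{cor:waist}.
Then $\calM^j(f^{-1}(y))\geq C^{-1}s^{j-n}$ for some $y\in Y$.
\end{lem}

\begin{proof}
By adding variables on which $\Phi$ does not depend, we may assume that $N\geq n$.
Write $k=n-j$.
Since $\R^N$ is simply connected, $f\circ\Phi$ lifts to a continuous map $\psi:\R^N\to\R^k$.
Take $z$ as in \eqref{eq:Gromov}, let $y$ be its image in $Y$, and set $X=f^{-1}(y)$.
Then $\Phi$ maps $\psi^{-1}(z)+(r/s)B^N$ into $X_r$, so
\[
C\vol(X_r)\geq\gamma_k((r/s)B^k)=(1+o(1))\,v_k(r/s)^k
\]
as $r\to0$.
\end{proof}

\begin{cor}\label{cor:lower}
The inequality $\GT(L)\geq1/\beta(L)$ holds.
\end{cor}

\begin{proof}
Take $\Phi$ and $C$ as in Definition \ref{def:GT}, and let $L'$ be a primitive sublattice of $L$ of rank $j$.
If $j=n$, then $C\det L'\geq1$ by comparison of total masses.
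Otherwise, the fibres of the quotient map from $\T_L$ to $\R^n/(L+\operatorname{span}L')$ are flat $j$-dimensional tori of volume $\det L'$, and $C\det L'\geq1$ by Lemma \ref{lem:waist}.
\end{proof}

\subsection{Transport along a heat flow}
Dots denote derivatives with respect to $t$.

\begin{prop}\label{prop:flow}
Suppose that $S,M:[0,\tau]\to\calP$ are smooth, and that
\begin{equation}\label{eq:BVP}
\dot S=M^{-1},\qquad \dot M=-\Sigma(S),\qquad M(0)=S(0)^{-1},\qquad M(\tau)=I .
\end{equation}
Then there is a $1$-Lipschitz map $\Phi:\R^n\to\T_L$ such that $\Phi_*\gamma_n=p_{S(\tau)}\,m$.
\end{prop}

\begin{proof}
Write $p_t$ for $p_{S(t)}$.
From the Fourier series in \eqref{eq:Poisson},
\[
\partial_tp_t=\frac1{4\pi}\tr(\dot S\,\nabla^2p_t)=-\operatorname{div}(p_tb_t),
\qquad\text{where}\quad
b_t=-\frac1{4\pi}\dot S\,\nabla\log p_t .
\]
The vector field $b_t$ is smooth and $L$-periodic.
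Its flow $\Psi_t$, starting from the identity, therefore consists of diffeomorphisms of $\R^n$ that descend to $\T_L$.
By the equation above, $p_t(\Psi_t(y))\det D\Psi_t(y)$ is independent of $t$, so $\Psi_\tau$ carries $p_0\,m$ to $p_\tau\,m$.
Hence the map
\[
\Phi(z)=\Psi_\tau(S(0)^{1/2}z)+L
\]
carries $\gamma_n$ to $p_\tau\,m$.

Fix $y,\zeta\in\R^n$, and set $v(t)=D\Psi_t(y)S(0)^{1/2}\zeta$.
Since $M\dot S=I$,
\[
M\dot v=-\frac1{4\pi}\nabla^2\log p_t(\Psi_t(y))\,v .
\]
It follows from \eqref{eq:BVP} and \eqref{eq:Hessian} that
\[
\frac{\mathrm d}{\mathrm dt}\ip{Mv}{v}
=-\ip{\Sigma(S)v}{v}-\frac1{2\pi}\ip{\nabla^2\log p_t(\Psi_t(y))\,v}{v}\leq0 .
\]
By the boundary conditions,
\[
|v(\tau)|^2\leq\ip{S(0)^{-1}v(0)}{v(0)}=|\zeta|^2 .
\]
Thus the derivative of $\Phi$ has norm at most $1$ everywhere.
\end{proof}

The density $p_{S(\tau)}$ is bounded by $e^{F(S(\tau))}$.
In view of \eqref{eq:nu}, our task is to find solutions of \eqref{eq:BVP} for which $F(S(\tau))$ is not much larger than $\log\nu$.

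\section{A variational problem}\label{sec:var}

For $X\in\calP$, define
\[
h(X)=\tr X-\log\det X-n ,
\]
and set $h(X)=\infty$ for all other symmetric matrices.
Then $h$ is nonnegative, convex and lower semicontinuous, and $h(I)=0$.

We say that a Lipschitz path $S:[0,\tau]\to\calP$ is \emph{admissible} if $\dot S\in\calP$ almost everywhere.
Its \emph{action} is
\[
\calA(S)=\int_0^\tau\bigl(2F(S(t))-h(\dot S(t))\bigr)\wrt{t}-h(S(0)),
\]
which may be $-\infty$.
Let $a(\tau)$ be the supremum of the actions of the admissible paths on $[0,\tau]$.
The path $t\mapsto(1+t)I$ shows that $a(\tau)\geq0$.
We call an admissible path \emph{reduced} if $S(0)\leq I$ and $\dot S\leq I$ almost everywhere.

\subsection{Existence of maximisers}

\begin{lem}\label{lem:exist}
For each $\tau>0$, the supremum $a(\tau)$ is finite and is attained by a reduced path.
\end{lem}

\begin{proof}
Given $X\in\calP$, let $X'$ be obtained by replacing the eigenvalues of $X$ that exceed $1$ by $1$.
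Then $X'\leq X$ and $h(X')\leq h(X)$.
Applying this operation to $S(0)$ and to each $\dot S(t)$, and then integrating, we turn an admissible path into a smaller reduced path.
Since $F$ is decreasing, the action does not decrease.
It therefore suffices to consider reduced paths.

Let $c$ denote constants that depend only on $L$ and $\tau$.
A reduced path satisfies $S(t)\leq(1+\tau)I$, so the second expression in \eqref{eq:Poisson} shows that $2F(S)\leq c-\log\det S$.
Since $\log x\leq x/2$ for all positive $x$,
\[
2F(S)-h(\dot S)\leq c+\log\det(S^{-1}\dot S)
\leq c+\frac12\tr(S^{-1}\dot S)
=c+\frac12\frac{\mathrm d}{\mathrm dt}\log\det S .
\]
Further, $-h(S(0))\leq n+\log\det S(0)$.
Integrating, we deduce that
\[
\calA(S)\leq c+\tfrac12\log\det S(0).
\]
Hence $a(\tau)$ is finite, and $\det S(0)$ is bounded away from $0$ along a maximising sequence of reduced paths.
These paths all take values in a fixed compact subset of $\calP$.

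After passing to a subsequence, we may suppose that the paths converge uniformly and that their derivatives converge weakly in $L^2$.
The terms of the action that involve $F(S)$ and $h(S(0))$ converge.
The functional $X\mapsto\int_0^\tau h(X(t))\wrt{t}$ is convex, and lower semicontinuous on $L^2$ by Fatou's lemma, so it is weakly lower semicontinuous.
Thus the limit path has action at least $a(\tau)$.
In particular $h(\dot S)$ is finite almost everywhere, so the limit is admissible, and it is reduced.
\end{proof}

For each $\tau$, we fix a reduced maximiser $S_\tau$.

\subsection{The Euler--Lagrange equation}

\begin{lem}\label{lem:EL}
Write $S=S_\tau$, and define
\[
M(t)=I+\int_t^\tau\Sigma(S(u))\wrt{u}.
\]
Then $S$ and $M$ are smooth and satisfy \eqref{eq:BVP}.
\end{lem}

\begin{proof}
Take a positive number $\eta$ and a symmetric matrix $B_0$.
Let $B$ be a bounded measurable function on $[0,\tau]$, with values in the symmetric matrices, that vanishes off the set where $\dot S\geq\eta I$.
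The path
\[
t\mapsto S(t)+\varepsilon B_0+\varepsilon\int_0^tB(u)\wrt{u}
\]
is admissible when $|\varepsilon|$ is small, and its action is differentiable in $\varepsilon$.
By Fubini's theorem, the derivative at $0$ is
\[
\int_0^\tau\tr\bigl((\dot S^{-1}-M)B\bigr)\wrt{t}+\tr\bigl((S(0)^{-1}-M(0))B_0\bigr).
\]
This vanishes, as $S$ maximises the action among all admissible paths.
Since $\eta$, $B_0$ and $B$ are arbitrary, $M(0)=S(0)^{-1}$ and $\dot S=M^{-1}$ almost everywhere.
The other two conditions in \eqref{eq:BVP} hold by the definition of $M$.
As $M$ is continuous and $M\geq I$, the pair $(S,M)$ is a classical solution of a smooth ordinary differential equation, and so is smooth.
\end{proof}

\subsection{Dependence on the length of the interval}

\begin{lem}\label{lem:growth}
If $F(S_\tau(\tau))\geq\lambda$ for all $\tau\geq1$, then $a(\tau)\geq2\lambda(\tau-1)$ for all $\tau\geq1$.
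\end{lem}

\begin{proof}
Extend $S_\tau$ to $[0,\tau+u]$ by giving it derivative $I$ on the new interval.
This shows that
\[
a(\tau+u)-a(\tau)\geq\int_0^u2F(S_\tau(\tau)+tI)\wrt{t}\geq0 .
\]
Hence $a$ is nondecreasing, and $a'(\tau)\geq2F(S_\tau(\tau))$ wherever $a$ is differentiable.
A nondecreasing function is differentiable almost everywhere, and its increments dominate the integrals of its derivative.
Since $a(1)\geq0$, the lemma follows.
\end{proof}

\section{The growth of the action and the main theorem}\label{sec:gen}

So far, the sublattices of $\Lambda$ have played no part in the construction.
We now use the canonical filtration to bound $a(\tau)$ from above.
For large $R$, the filtration divides $S^{1/2}\Lambda$ into three pieces: a dense piece, on which the slopes $\mu_i$ are at most $-R$, a sparse piece, on which they exceed $R$, and an intermediate piece.
Only the intermediate piece contributes an appreciable error to $F(S)$.

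\begin{lem}\label{lem:theta}
Given $\varepsilon>0$, there exist $R>0$ and $K\geq1$ such that
\[
2F(S)+d_S(W(S,R))\leq\varepsilon+\bigl(\rk W(S,R)-\rk W(S,-R)\bigr)\log K
\qquad\forall S\in\calP.
\]
\end{lem}

\begin{proof}
Choose $R$ such that $2n\omega(R)\leq\varepsilon$, and set $K=e^{2\omega(-R)}$.
By \eqref{eq:submult} and Poisson summation, in the notation of Section \ref{ssec:HN},
\begin{align*}
2F(S)+d_S(W(S,R))
&\leq\sum_i2\log\rho(Q_i)+\sum_{\mu_i\leq R}n_i\mu_i\\
&=\sum_{\mu_i>R}2\log\rho(Q_i)+\sum_{\mu_i\leq R}2\log\rho(Q_i^*) .
\end{align*}
Since $Q_i$ and $Q_i^*$ are semistable, $\log\rho(Q_i)\leq\omega(\mu_i)$ and $\log\rho(Q_i^*)\leq\omega(-\mu_i)$.
Each term for which $\mu_i>R$ or $\mu_i\leq-R$ is therefore at most $2\omega(R)$.
Each remaining term is at most $\log K$, and there are at most $\rk W(S,R)-\rk W(S,-R)$ of these.
\end{proof}

\begin{prop}\label{prop:upper}
Given $\varepsilon>0$, there is a constant $C_\varepsilon$ such that
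\[
a(\tau)\leq(2\log\nu+\varepsilon)\tau+C_\varepsilon
\qquad\forall\tau>0 .
\]
\end{prop}

\begin{proof}
Take $R$ and $K$ as in Lemma \ref{lem:theta}, and write $S=S_\tau$.
If $X,X'\in\calP$ and $X\leq e^uX'$, where $u\geq0$, then $d_X(W)\leq d_{X'}(W)+nu$ for all $W$.
Hence the functions $G_r$ in \eqref{eq:G} are locally Lipschitz on $\calP$, and the functions
\[
g_\pm(t)=G_{\pm R}(S(t))
\]
are Lipschitz on $[0,\tau]$.

Fix a point $t$ of $(0,\tau)$ at which $S$, $g_+$ and $g_-$ are differentiable and $\dot S\in\calP$.
Almost all points have these properties.
Let $W_\pm=W(S(t),\pm R)$, and write $E_\pm$ for the span of $W_\pm$ and $k_\pm$ for its rank.
Choose a basis $e_1,\dots,e_{k_+}$ of $E_+$ that is orthonormal for the form $S(t)$ and whose first $k_-$ elements span $E_-$, and set $x_i=\ip{\dot S(t)e_i}{e_i}$.

The function
\[
u\mapsto g_\pm(u)-\bigl(\pm Rk_\pm-d_{S(u)}(W_\pm)\bigr)
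\]
is nonnegative and vanishes at $t$, so its derivative vanishes there.
By \eqref{eq:d}, this means that
\begin{equation}\label{eq:envelope}
-\dot g_\pm(t)=\sum_{i\leq k_\pm}x_i .
\end{equation}

We now estimate the integrand of the action at $t$.
By \eqref{eq:Fischer} and the inequality $\log x\leq x-1$,
\begin{equation}\label{eq:step1}
-h(\dot S)\leq\log\det(\dot S|_{E_+})+\tr(\dot S|_{E_+^\perp})-(n-k_+)-\tr\dot S+n
\leq\log\det(\dot S|_{E_+})+k_+ .
\end{equation}
By Hadamard's inequality in the basis $(e_i)$, followed by \eqref{eq:d} and \eqref{eq:nu},
\begin{equation}\label{eq:step2}
\log\det(\dot S|_{E_+})\leq\log\det(S|_{E_+})+\sum_{i\leq k_+}\log x_i
\leq d_S(W_+)+2\log\nu+\sum_{i\leq k_+}\log x_i .
\end{equation}
We use the bound $\log x_i\leq x_i-1$ when $i\leq k_-$, and the bound $\log x_i\leq Kx_i-1-\log K$ otherwise.
With \eqref{eq:envelope}, these give
\begin{equation}\label{eq:step3}
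k_++\sum_{i\leq k_+}\log x_i\leq-\dot g_--K(\dot g_+-\dot g_-)-(k_+-k_-)\log K .
\end{equation}
When we combine \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} with Lemma \ref{lem:theta}, the terms in $\log K$ cancel, and
\[
2F(S)-h(\dot S)\leq2\log\nu+\varepsilon-\dot g_--K(\dot g_+-\dot g_-)
\]
almost everywhere.

From \eqref{eq:G}, $0\leq G_{-R}\leq G_0$ and $0\leq G_R-G_{-R}\leq2nR$.
Integration therefore yields
\[
a(\tau)\leq(2\log\nu+\varepsilon)\tau+2nRK+G_0(S(0))-h(S(0)).
\]
Finally, $S(0)\leq I$, so $\det(S(0)|_E)\geq\det S(0)$ for all subspaces $E$, by \eqref{eq:Fischer}.
It follows from \eqref{eq:d} and \eqref{eq:nu} that $G_0(S(0))\leq2\log\nu-\log\det S(0)$, whence
\[
G_0(S(0))-h(S(0))\leq2\log\nu+n .
\]
We may take $C_\varepsilon=2nRK+2\log\nu+n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:growth} and Proposition \ref{prop:upper} show that
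\[
\inf_{\tau\geq1}F(S_\tau(\tau))\leq\log\nu .
\]
By Lemma \ref{lem:EL} and Proposition \ref{prop:flow}, for each positive integer $i$ there is a $1$-Lipschitz map $\Phi_i:\R^n\to\T_L$ such that $(\Phi_i)_*\gamma_n\leq(\nu+1/i)\,m$.
Since $\T_L$ is compact, the Arzel\`a--Ascoli theorem provides a subsequence that converges locally uniformly to a $1$-Lipschitz map $\Phi$.
By dominated convergence,
\[
\int_{\R^n}\varphi\circ\Phi\wrt{\gamma_n}\leq\nu\int_{\T_L}\varphi\wrt{m}
\]
for all nonnegative continuous functions $\varphi$ on $\T_L$.
Thus $\Phi_*\gamma_n\leq\nu m=\vol/\beta(L)$.
Together with Corollary \ref{cor:lower}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Haar}]
By dilating $L$, we may suppose that $s=1$.
A probability measure is equal to $m$ if and only if it is bounded by $\vol/\det L$.
By Theorem \ref{thm:main}, the required map exists if and only if $\beta(L)=\det L$.
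By \eqref{eq:nu}, this holds if and only if $\Lambda$ is weakly stable, that is, $\delta(L)\leq1$.
When $\det L=1$, the condition $\beta(L)=\det L$ says that $L$ is stable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:waist}]
Choose $s>0$ such that $\log s$ is the slope of a supporting line to $P_L$ at $j$.
Then $s^{j-\rk L'}\det L'\geq\exp P_L(j)$ for all sublattices $L'$ of $L$, that is,
\[
s^j\beta(s^{-1}L)\geq\exp P_L(j).
\]
Applying Theorem \ref{thm:main} to $s^{-1}L$ and dilating by $s$, we obtain an $s$-Lipschitz map $\Phi:\R^n\to\T_L$ such that $\Phi_*\gamma_n\leq C\vol$, where $C^{-1}=s^n\beta(s^{-1}L)$.
The inequality now follows from Lemma \ref{lem:waist}.

If $L'$ has rank $j$ and $\log\det L'=P_L(j)$, then $L'$ is primitive.
All the fibres of the quotient map from $\T_L$ to $\R^n/(L+\operatorname{span}L')$ then have volume $\exp P_L(j)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:functional}]
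Write $\delta=\delta(L)$, and let $\Phi$ be a $\delta$-Lipschitz map such that $\Phi_*\gamma_n=m$.
Then $\Phi^{-1}(X_r)$ contains the $r/\delta$-neighbourhood of $\Phi^{-1}(X)$.
Part (1) follows, since half-spaces have the smallest neighbourhoods among sets of given gaussian measure.
Likewise, Gross's inequality $2\pi\Ent_{\gamma_n}(\varphi^2)\leq2\int|\nabla\varphi|^2\wrt{\gamma_n}$, applied to $\varphi=f\circ\Phi$, shows that $\alpha(L)\geq2\pi/\delta^2$.
Both gaussian inequalities may be found in \cite{BGL}.

For the upper bound, take a quotient torus $T'$ of $\T_L$, of dimension $k\geq1$ and volume $\delta^k$.
It inherits the logarithmic Sobolev inequality of $\T_L$.
Let $q$ be the density, relative to the Haar probability measure of $T'$, of the projection of a gaussian measure with covariance $\sigma I$.
Projection increases neither differential entropy nor Fisher information, so
\[
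\Ent(q)\geq k\log\delta-\frac k2\log(2\pi e\sigma)
\qquad\text{and}\qquad
\int_{T'}|\nabla\sqrt q|^2\leq\frac{k}{4\sigma}.
\]
Take $\sigma=\delta^2/(2\pi e^2)$.
Then $\Ent(q)\geq k/2$, and hence $\alpha(L)\leq1/\sigma$.
\end{proof}

\section{Remarks}\label{sec:rem}

\subsection{Strongly log-concave lifts}
Suppose that $L$ is stable and that $f$ is a probability density on $\R^n$ that projects to $m$.
Suppose also that $f$ is $\alpha$-strongly log-concave, that is, $f(x)e^{\alpha|x|^2/2}$ is log-concave.
Then $f\leq1$ almost everywhere.
If $x_0$ is the maximum point of the upper semicontinuous version of $f$, it follows that
\[
f(x)\leq e^{-\alpha|x-x_0|^2/2}.
\]
Integrating, we see that $\alpha\leq2\pi$.
Equality would force $f$ to be a translate of $e^{-\pi|x|^2}$, whose periodisation is not constant.
Thus $\alpha<2\pi$, and the Lipschitz bound $(2\pi/\alpha)^{1/2}$ supplied by Caffarelli's theorem is strictly larger than the optimal value $1$ in Corollary \ref{cor:Haar}.

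\subsection{Compact connected abelian groups}
As the bounds in Corollary \ref{cor:functional} do not involve the dimension, they pass to projective limits of tori.
Let $G$ be a nontrivial compact connected abelian group with dual group $\Gamma$, and equip $\Gamma\otimes\R$ with an inner product.
Each finitely generated subgroup $W$ of $\Gamma$ is then a lattice.
Let $\alpha(G)$ be the largest $\alpha$ such that
\[
\alpha\Ent(f^2)\leq8\pi^2\sum_{k\in\Gamma}|k|^2|\hat f(k)|^2
\]
for all real trigonometric polynomials $f$ on $G$.
The polynomials with spectrum in $W$ may be identified with the trigonometric polynomials on $\T_{W^*}$, so $\alpha(G)=\inf_W\alpha(W^*)$.
Hence
\[
2\pi\inf_W(\det W)^{2/\rk W}\leq\alpha(G)\leq2\pi e^2\inf_W(\det W)^{2/\rk W},
\]
where $W$ runs over the nonzero finitely generated subgroups of $\Gamma$.

\end{document}
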